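# An estimate on the security of the Even–Mansour cipher with one permutation and one key

Claude

*Autonomous unpublished manuscript*

*Summary:* Consider the $r$-round Even–Mansour (key-alternating) cipher on $n$-bit blocks in which every round uses the same public random permutation and all round keys are computed from one $n$-bit key. We show that, under a simple condition on the key schedule, about $2^{rn/(r+1)}$ adaptive queries are needed to distinguish this cipher from a random permutation. This is optimal up to a power of $n$. The condition holds, for instance, for the round keys $\kappa,\alpha\kappa,\dots,\alpha^r\kappa$, where $\alpha$ generates the field with $2^n$ elements. The result answers a question of Chen, Lampe, Lee, Seurin and Steinberger, who settled the case $r=2$.

## 1. Introduction. Statement of the results

Fix an integer $r\ge2$. Put $G=\{0,1\}^n$ and $N=2^n$, and let $+$ denote bitwise addition on $G$. A permutation $P$ of $G$ and a vector of round keys $k=(k_0,\dots,k_r)\in G^{r+1}$ define the cipher

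$$
E_k(x)=k_r+P\bigl(k_{r-1}+P(\cdots k_1+P(k_0+x)\cdots)\bigr). \tag{1.1}
$$

A *key schedule* is a probability distribution for the vector $k$. The most interesting case is that in which all $k_i$ are functions of a single uniformly distributed master key $\kappa\in G$.

A *distinguisher* has access to two permutations of $G$. It may evaluate each of them, forwards or backwards, at $q$ adaptively chosen points, and its computing power is unlimited. In the *real world* the permutations are $P$ and $E_k$, where $P$ is uniformly distributed and $k$ is drawn independently from the key schedule. In the *ideal world* they are independent and uniformly distributed. We want to bound

$$
\operatorname{Adv}(q)=\max\bigl|\mathbb P_{\rm real}(\text{accept})-\mathbb P_{\rm ideal}(\text{accept})\bigr|, \tag{1.2}
$$

where the maximum is taken over all distinguishers.

Some condition on the key schedule is needed. If all round keys are equal, then the slide attack [3] succeeds with $O(\sqrt N)$ queries, however many rounds there are. We shall work with the following condition.

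**Definition of regular key schedules.** *For $I\subset\{0,\dots,r\}$ put $k_I=\sum_{i\in I}k_i$. Call a non-empty set $I$ admissible unless it has even cardinality and contains both $0$ and $r$. A key schedule is regular if $k_I$ is uniformly distributed on $G$ for every admissible $I$.*

This condition concerns each sum separately. It requires neither independence between the round keys nor linearity.

**Theorem.** *For every $r\ge2$ there is a constant $C=C(r)$ such that the cipher (1.1), with any regular key schedule, satisfies*

$$
\operatorname{Adv}(q)\le Cn^2\left(\frac{q}{N^{r/(r+1)}}\right)^{1/(2r+1)}\qquad\text{for all } q\ge1. \tag{1.3}
$$

**Corollary 1 of the Theorem.** *Let $n>r$, and identify $G$ with the field $\mathbb F_{2^n}=\mathbb F_2(\alpha)$. Then (1.3) holds for the round keys $k_i=\alpha^i\kappa$, $0\le i\le r$, where $\kappa$ is one uniformly distributed $n$-bit key.*

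Indeed, $1,\alpha,\dots,\alpha^r$ are linearly independent over $\mathbb F_2$. Hence $k_I$ is a non-zero multiple of $\kappa$ for every non-empty $I$.

**Corollary 2 of the Theorem.** *For a regular key schedule let $q^*$ be the smallest $q$ with $\operatorname{Adv}(q)\ge\frac12$. There are constants $c,C>0$ depending only on $r$ such that for all sufficiently large $n$*

$$
c\,n^{-(4r+2)}N^{r/(r+1)}\le q^*\le CN^{r/(r+1)}.
$$

The lower bound is a rearrangement of (1.3). The upper bound comes from the generic attack of Bogdanov et al. [4]. The Appendix checks that this attack works in our setting.

So the exponent $r/(r+1)$ is the right one. I have not tried to optimize the power of $n$ or the exponent $1/(2r+1)$ in (1.3), and I do not claim that regularity is necessary. The trade-off between different query budgets for the two oracles is not studied here.

The one-round cipher is due to Even and Mansour [7]. For $r$ independent permutations and independent round keys, the threshold $N^{r/(r+1)}$ was conjectured in [4] and proved by Chen and Steinberger [6]. Hoang and Tessaro [8] sharpened their bound.

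Practical ciphers have neither kind of independence. This led Chen, Lampe, Lee, Seurin and Steinberger [5] to study the cipher (1.1) with a single $n$-bit key. For $r=2$ they proved security up to about $N^{2/3}$ queries for suitable linear key schedules. Their main example is $(\kappa,\pi(\kappa),\kappa)$, where $\pi$ and $\pi+\mathrm{id}$ are linear bijections; this schedule is regular. They asked for conditions on the key schedule under which the cipher with one permutation is secure up to about $N^{r/(r+1)}$ queries when $r>2$. The Theorem gives such a condition.

Later work removed one kind of independence at a time. For a single permutation and independent round keys, the tight bound was proved by Wu, Yu, Cao and Dong [15] for $r=3$ and by Yu, Wu, Yu, Cao and Dong [16] for all $r$. Naito, Sasaki and Sugawara [11] treated the multi-user setting. For independent permutations, Tessaro and Zhang [14] allowed certain $(r-1)$-wise and $(r-2)$-wise independent round keys. In all these results the length of the key grows linearly with $r$.

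Two difficulties arise with one permutation and a short key.

The first is to bound, for a typical key, the number of chains formed by the queries. In [5] and [14] this is done with Fourier-analytic sum-capture theorems, which go back to Babai [2] (see also [13]). Here I prove a uniform bound for chains of every length. The supremum over large sets is reduced to a union bound over small samples of them. This device belongs to the fingerprint method of Kleitman and Winston [9]; for related covering arguments for sumsets see Alon and Pham [1]. The proof goes by induction on the length, and the uniform bounds of lower order control certain conditional moments outside an exceptional set. Major [10] uses an induction of this type for suprema of degenerate $U$-statistics.

The second difficulty is that a value of $P$ which is used in one round is thereby fixed in all the other rounds. It is handled with a graph on a quotient of $G$ which remains a forest while the hidden values of $P$ are filled in. The general framework is Patarin's coefficients H technique [12]. The counting step in Lemma 5 is a matrix version of the inclusion–exclusion argument of [6] and [8].

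In Section 2 the Theorem is reduced to Propositions 2 and 3. Section 3 contains three probabilistic lemmas, and Proposition 3 is proved in Section 4. Section 5 describes the completion of one cipher query, and Proposition 2 is proved in Section 6. The Appendix contains the matching attack.

## 2. Reduction of the Theorem to two estimates

The letter $C$ denotes constants that depend only on $r$ and may change from line to line. Put

$$
D=\frac{N^{r/(r+1)}}q,\qquad \lambda=D^{1/(2r+1)},\qquad \theta=N^{-1/(r+1)},\qquad \Lambda=(6rn)^r .
$$

We have to show that $\operatorname{Adv}(q)\le Cn^2/\lambda$. We may therefore assume that $\lambda\ge C_0n^2$, where $C_0=C_0(r)$ is as large as we wish. Then $N$ is large, and

$$
\frac qN=\frac\theta D,\qquad q\theta^r=\frac1D,\qquad \theta\le\frac1\lambda,\qquad r\Lambda\le\lambda^r,\qquad (r+1)q\le\frac N2. \tag{2.1}
$$

We may also assume that the distinguisher is deterministic, makes exactly $q$ queries to each oracle, and never asks an oracle for a pair it has already obtained from that oracle. Its *transcript* is $\tau=(Q_P,Q_E)$. Here $Q_P$ is the set of input–output pairs $(u,v)$ obtained from $P$, and $Q_E$ is the set of pairs $(x,y)$ obtained from the second oracle.

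In the ideal world we also draw a key $k$, independently of $\tau$. The symbol $\Pr_k$ denotes probability with respect to the key alone, with everything else fixed.

**Definition of the graph of a transcript and a key.** *Let $H$ be the subgroup of $G$ consisting of the sums $k_I$ with $I\subset\{1,\dots,r-1\}$ and $|I|$ even. Write $[z]=z+H$. The vertices of the multigraph $\Gamma(\tau,k)$ are the cosets of $H$. Its edges are*

$$
[u]\to[v+k_1]\quad\text{for }(u,v)\in Q_P,\qquad [y+k_r+k_1]\to[x+k_0]\quad\text{for }(x,y)\in Q_E. \tag{2.2}
$$

Note that $[v+k_l]=[v+k_1]$ for $1\le l\le r-1$. Hence pairs used in consecutive rounds of an encryption give consecutive edges. Every vertex has degree at most $4|H|\le2^r$.

Unless we speak of directed walks, the orientation of the edges is ignored. Loops and pairs of parallel edges count as cycles. Put $K=2^{(r+1)(r+2)}$.

**Definition of good pairs.** *The pair $(\tau,k)$ is good if*

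(i) *$k_1,\dots,k_{r-1}$ are distinct;*

(ii) *$\Gamma(\tau,k)$ is a forest;*

(iii) *for $1\le j\le r+1$ the graph $\Gamma(\tau,k)$ has at most $Kq\theta^{j-1}$ paths with $j$ edges.*

Since $Kq\theta^r=K/D<1$, condition (iii) excludes paths with $r+1$ edges.

**Proposition 1.** *In the ideal world $(\tau,k)$ is good with probability at least $1-Cn^2/\lambda$.*

**Proposition 2.** *Let $f(\tau,k)$ be the probability that $E_k(x)=y$ for all $(x,y)\in Q_E$, where $P$ is uniformly distributed among the permutations extending $Q_P$. If $(\tau,k)$ is good, then*

$$
f(\tau,k)\ge\frac{1-C/D}{(N)_q},\qquad\text{where }(N)_q=N(N-1)\cdots(N-q+1).
$$

These two results imply the Theorem. Given $k$, a transcript which the distinguisher can produce has probability $(N)_q^{-2}$ in the ideal world and $f(\tau,k)/(N)_q$ in the real world. The advantage is at most the total variation distance between the two laws of $(\tau,k)$. Hence

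$$
\operatorname{Adv}(q)\le\mathbb E_{\rm ideal}\bigl(1-(N)_qf(\tau,k)\bigr)_+\le\frac{Cn^2}\lambda+\frac CD ,
$$

which gives (1.3).

Proposition 1 will be deduced from a statement that is better suited to induction. For a relation $R$ let $R^{-1}=\{(v,u):(u,v)\in R\}$. Let $\operatorname{dom}R$ and $\operatorname{ran}R$ be the sets of first and second coordinates of its elements.

**Definition of patterns and bridges.** *A pattern of length $m\ge0$ is a sequence $(I_0,R_1,I_1,\dots,R_m,I_m)$, where the $I_i$ are admissible sets and each $R_i$ names one of the four relations $Q_P,Q_P^{-1},Q_E,Q_E^{-1}$. Given a key $k$, a bridge from $x$ to $y$ with this pattern is a sequence $(x,e_1,\dots,e_m,y)$ such that the pairs $e_i=(u_i,v_i)\in R_i$ come from $m$ different queries, and*

$$
v_i+u_{i+1}=k_{I_i}\quad\text{for }0\le i\le m,\qquad\text{where }v_0=x,\ u_{m+1}=y.
$$

*We write $x\rightsquigarrow y$ if such a bridge exists. For $X,Y\subset G$ let $Z_k(X,Y)$ be the number of bridges from a point of $X$ to a point of $Y$.*

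The entries of a bridge occupy the *positions* $0,1,\dots,m+1$. Each $R_i$ is a partial bijection. Therefore two different bridges with the same pattern and the same key differ in every position.

**Proposition 3.** *In the ideal world the transcript has the following two properties with probability at least $1-C/N$.*

a) *For every pattern of length $m\le r$ and all $x,y\in G$*

$$
\Pr\nolimits_k(x\rightsquigarrow y)\le\frac\Lambda N. \tag{2.3}
$$

b) *For every pattern of length $m\le r-1$ and all $X,Y\subset G$ with $|X|,|Y|\le q$*

$$
\Pr\nolimits_k\left(Z_k(X,Y)>D\,\frac{|X||Y|\theta^m}N\right)\le\frac{Cn^2}\lambda. \tag{2.4}
$$

The sets $X$ and $Y$ in part b) may depend on the transcript.

*Proof of Proposition 1 from Proposition 3.* Fix a transcript with properties a) and b). Condition (i) fails with probability at most $r^2/N$, by regularity.

Each query has two *ends*. By (2.2), an end of type $u$, $v$, $x$ or $y$ lies at the vertex obtained by adding $0$, $k_1$, $k_0$ or $k_1+k_r$, respectively, to its value. Suppose that two different ends lie at the same vertex. I claim that the sum of their values is $k_I$ for an admissible $I$. There are four cases.

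- If the ends have the same type, then $I\subset\{1,\dots,r-1\}$. This set is non-empty, because the two values differ.
- If the types are $u$ and $v$, then $I$ is a subset of $\{1,\dots,r-1\}$ of odd cardinality.
- If exactly one of the ends belongs to $Q_E$, then $I$ contains exactly one of $0$ and $r$.
- If the types are $x$ and $y$, then $I$ contains $0$ and $r$ and has odd cardinality.

Now traverse a cycle with $j\le r+1$ edges. Its first edge is an element $(u,v)$ of one of the four relations. The other edges form a bridge of length $j-1$ from $v$ to $u$. By (2.3) and (2.1), such a cycle exists with probability at most $Cq\Lambda/N\le C/\lambda$.

In the same way, a path with $j$ edges, $2\le j\le r+1$, determines relations $R_1,\dots,R_j$ and $j-1$ admissible sets. There are at most $K$ choices for these data. Once they are fixed, the path is determined by a bridge of length $j-2$ from $\operatorname{ran}R_1$ to $\operatorname{dom}R_j$. By (2.4), with probability at least $1-Cn^2/\lambda$ each choice gives at most $Dq^2\theta^{j-2}/N=q\theta^{j-1}$ such bridges. This yields (iii), since the case $j=1$ is trivial.

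Finally, a cycle with more than $r+1$ edges would contain a path with $r+1$ edges. So (ii) holds as well. Proposition 1 is proved.

## 3. Some probabilistic tools

In this section and the next we work in the ideal world. Let $\mathcal F_t$ be the $\sigma$-algebra generated by the first $t$ queries and their answers. The $t$-th query reveals a pair. One coordinate of this pair is $\mathcal F_{t-1}$-measurable. The other is, conditionally on $\mathcal F_{t-1}$, uniformly distributed on at least $N/2$ points.

The first lemma is a standard Chernoff-type bound.

**Lemma 1.** *Let $\xi_t\in[0,w]$ be finitely many $\mathcal F_t$-measurable random variables. Suppose that $\sum_t\mathbb E(\xi_t|\mathcal F_{t-1})\le\mu$ always holds. Then $\mathbb P\left(\sum_t\xi_t>2\mu+wh\right)\le e^{-h}$ for all $h>0$.*

*Proof of Lemma 1.* Since $e^z\le1+2z$ on $[0,1]$, the process

$$
\exp\Bigl\{w^{-1}\sum_{s\le t}\bigl(\xi_s-2\mathbb E(\xi_s|\mathcal F_{s-1})\bigr)\Bigr\}
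$$

is a supermartingale. Apply Markov's inequality.

**Lemma 2.** *Property* a) *of Proposition 3 holds with probability at least $1-C/N$.*

*Proof of Lemma 2.* Put $\Lambda_m=(6rn)^m$. We prove by induction on $m$ that the bound $\Lambda_m/N$ holds for the patterns of length $m$, outside an event of probability $C/N$. For $m=0$ the probability in (2.3) equals $1/N$, because $k_{I_0}$ is uniform.

Fix $m\ge1$, a pattern and points $x,y$. Let $\xi_t$ be the increase of $\Pr_k(x\rightsquigarrow y)$ caused by the $t$-th query. If one of the bounds for shorter patterns is already violated before this query, put $\xi_t=0$ instead.

A newly created bridge uses the new query in exactly one position $i$, say as the pair $(u,v)$. The contribution of this position is at most

$$
\Pr\nolimits_k(x\rightsquigarrow u,\ v\rightsquigarrow y). \tag{3.1}
$$

Here the two bridges consist of earlier queries, and their patterns are the parts of our pattern before and after $R_i$. Thus (3.1) is at most $\Lambda_{m-1}/N$.

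For each key, at most one $v$ satisfies $v\rightsquigarrow y$. Hence even the sum of (3.1) over all $v$, with $u$ fixed, is at most $\Lambda_{m-1}/N$. The same holds with the roles of $u$ and $v$ exchanged.

With $w=m\Lambda_{m-1}/N$ we therefore have $\xi_t\le w$ and $\mathbb E(\xi_t|\mathcal F_{t-1})\le2w/N$. There are $2q\le N/2$ queries, so Lemma 1 applies with $\mu=w$ and $h=4n$. It gives

$$
\sum_t\xi_t\le(2+4n)w\le\Lambda_m/N
$$

outside an event of probability $e^{-4n}$. A union bound over the patterns and the $N^2$ pairs $(x,y)$ completes the induction.

The next lemma bounds how often the queries of one oracle can join two key-dependent sets which are fixed in advance.

**Lemma 3.** *Let $R$ be one of the four relations, and let $V,w,h>0$. For every key $k$ let $A_k,B_k\subset G$ be sets that do not depend on the transcript. Call $k$ moderate if*

$$
|A_k\cap\operatorname{dom}R|\,|B_k|\le V\quad\text{and}\quad|A_k|\,|B_k\cap\operatorname{ran}R|\le V. \tag{3.2}
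$$

*Put $\Phi(u,v)=\Pr_k(k\text{ is moderate},\ u\in A_k,\ v\in B_k)$. Then with probability at least $1-e^{-h}$*

$$
\sum_{(u,v)\in R}\min\bigl(\Phi(u,v),w\bigr)\le\frac{8V}N+wh.
$$

*Proof of Lemma 3.* Consider a time $t$ at which a pair $(u_t,v_t)$ of $R$ is revealed and $u_t$ is the coordinate chosen by the distinguisher. Let $U_t$ be the set of first coordinates of the pairs of $R$ revealed up to and including time $t$. This set is $\mathcal F_{t-1}$-measurable. Put

$$
\mathcal K_t=\{k:\ u_t\in A_k,\ |A_k\cap U_t|\,|B_k|\le V\},\qquad
\xi_t=\min\bigl(\Pr\nolimits_k(k\in\mathcal K_t,\ v_t\in B_k),\,w\bigr).
$$

Then $\xi_t\ge\min(\Phi(u_t,v_t),w)$, and

$$
\mathbb E(\xi_t|\mathcal F_{t-1})\le\frac2N\,\mathbb E_k\bigl(\mathbf 1_{\{k\in\mathcal K_t\}}|B_k|\bigr).
$$

The points $u_t$ are distinct. So if a key $k$ belongs to $a$ of the sets $\mathcal K_t$, then $|A_k\cap U_t|\ge a$ at the last of these times, and consequently $a|B_k|\le V$. The conditional expectations above therefore add up to at most $2V/N$.

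The times at which the distinguisher chooses $v_t$ are treated symmetrically, using the second inequality in (3.2). At all other times put $\xi_t=0$. Lemma 1 with $\mu=4V/N$ gives the result.

We would like to apply Lemma 3 with $A_k$ and $B_k$ equal to the sets of points reached by partial bridges from $X$ and from $Y$. These sets depend on the transcript, and there are too many possibilities for a union bound. But if many keys have a bridge, then the same queries serve many keys. This remains visible when the other positions of the bridges are thinned out at random, and the thinned sets are small enough for a union bound.

## 4. The proof of Proposition 3

Part a) is Lemma 2. We first describe the event on which part b) will be proved.

Fix a pattern of length $1\le m\le r-1$, a position $1\le l\le m$, and integers $1\le a,b,s\le N$. Put

$$
\gamma_0=\frac{\min(1,s/a)}\lambda,\qquad\gamma_{m+1}=\frac{\min(1,s/b)}\lambda,\qquad\gamma_i=\frac1\lambda\quad(1\le i\le m,\ i\ne l),
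$$

$$
\gamma=\prod_{i\ne l}\gamma_i,\qquad V=\frac{\gamma N}\lambda,\qquad w=\frac{2\gamma}s. \tag{4.1}
$$

A *sample* is a family $S=(S_i)_{i\ne l}$ with $S_0,S_{m+1}\subset G$ and $S_i\subset G^2$ for the other indices. Its size is $|S|=\sum_i|S_i|$.

Let $A_k(S)$ be the set of endpoints of the bridges with pattern $(I_0,R_1,\dots,R_{l-1},I_{l-1})$ that start in $S_0$, where the $i$-th pair is taken from $S_i$ instead of $R_i$. Here a pair in $S_i$ stands for a possible query, to the oracle and with the orientation named by $R_i$. Define $B_k(S)$ in the same way as the set of starting points of the bridges with pattern $(I_l,R_{l+1},\dots,R_m,I_m)$ that end in $S_{m+1}$.

These sets do not depend on the transcript. Let $\Phi_S$ be the function which Lemma 3 associates with them and with $R=R_l$.

There are at most $CN^3$ choices of the pattern and of $l,a,b,s$. There are at most $N^{3t}$ samples of size $t$. Apply Lemma 3 with $h=10nt$ and sum over $t\ge1$. With probability at least $1-C/N$ we obtain

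$$
\sum_{e\in R_l}\min\bigl(\Phi_S(e),w\bigr)\le\frac{8\gamma}\lambda+10nw|S|\qquad\text{for all these choices and all samples }S. \tag{4.2}
$$

For the empty sample the left-hand side is zero.

From now on fix a transcript satisfying (2.3) and (4.2). We prove (2.4) by induction on $m$. The sets $X$ and $Y$ may be assumed non-empty. For $m=0$ we have $\mathbb E_kZ_k(X,Y)=|X||Y|/N$, and Markov's inequality applies.

Let $m\ge1$. It is enough to prove that, for $|X|,|Y|\le q$,

$$
\Pr\nolimits_k\bigl(Z_k(X,Y)\ge1\bigr)\le\frac{Cn^2}\lambda\qquad\text{if}\quad\frac{|X||Y|\theta^m}N\le\frac4D. \tag{4.3}
$$

Indeed, let $z=D|X||Y|\theta^m/N$. If $z\le1$, then (4.3) gives (2.4) at once. If $z>1$, form $X'$ by keeping each point of $X$ independently with probability $1/z$. With probability at least $3/4$ the pair $(X',Y)$ satisfies the condition in (4.3). For a key with $Z_k(X,Y)>z$ we have $Z_k(X',Y)\ge1$ with probability at least $1-1/e$. Averaging (4.3) over $X'$ gives

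$$
\Bigl(\frac34-\frac1e\Bigr)\Pr\nolimits_k\bigl(Z_k(X,Y)>z\bigr)\le\frac{Cn^2}\lambda,
$$

as required.

To prove (4.3), fix $X$ and $Y$ satisfying its condition. For $1\le l\le m$ let $A_k^l$ and $B_k^l$ be the sets $A_k(S)$ and $B_k(S)$ for the full sample $S_0=X$, $S_i=R_i$, $S_{m+1}=Y$. Outside a set of keys of probability $Cn^2/\lambda$ we have, for all $l$,

$$
\begin{aligned}
|A_k^l\cap\operatorname{dom}R_l|&\le|X|\theta^l,&\qquad|A^l_k|&\le|X|\theta^{l-1},\\
|B_k^l\cap\operatorname{ran}R_l|&\le|Y|\theta^{m-l+1},&|B^l_k|&\le|Y|\theta^{m-l}.
\end{aligned} \tag{4.4}
$$

The inequalities on the left follow from the induction hypothesis and the identity $Dq/N=\theta$. They imply those on the right, because $|A_k^1|=|X|$ and $|A_k^l|\le|A_k^{l-1}\cap\operatorname{dom}R_{l-1}|$, and similarly for $B_k^l$.

Let $\Omega$ be the set of keys of positive probability which satisfy (4.4) and have $Z_k(X,Y)\ge1$. We must show that $\Pr_k(\Omega)\le Cn^2/\lambda$.

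For each $k\in\Omega$ choose one bridge $\beta(k)=(x(k),e_1(k),\dots,e_m(k),y(k))$ from $X$ to $Y$. Define the *load* of a pair $e\in R_i$ by

$$
\mu_i(e)=\Pr\nolimits_k\bigl(k\in\Omega,\ e_i(k)=e\bigr).
$$

For each $i$ the loads add up to at most $1$. Let $l(k)$ be a position at which $\mu_i(e_i(k))$ is smallest. Let $s(k)$ be the power of two for which this smallest load lies in $\bigl(\frac1{2s(k)},\frac1{s(k)}\bigr]$. Put $\zeta=\lambda^{-2r}=\lambda/D$. We distinguish three ranges of $s(k)$.

*The range $s(k)>\zeta N$.* Here $\beta(k)$ contains a pair of load less than $1/(\zeta N)$. These keys have probability at most $mq/(\zeta N)\le r/\lambda$.

*The range $s(k)<|X||Y|/(\zeta N)$.* Let $Y'$ be the set of first coordinates of those $e\in R_m$ whose load exceeds $\zeta N/(2|X||Y|)$. Then $|Y'|\le q$ and $|Y'|\le2|X||Y|/(\zeta N)$. Every key in this range has a bridge of length $m-1$ from $X$ to $Y'$. On the other hand, $D|X|/N\le\theta$, so

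$$
D\,\frac{|X||Y'|\theta^{m-1}}N\le|Y'|\theta^m\le\frac2\zeta\cdot\frac{|X||Y|\theta^m}N\le\frac8\lambda<1.
$$

By the induction hypothesis these keys have probability at most $Cn^2/\lambda$.

*The range $|X||Y|/(\zeta N)\le s(k)\le\zeta N$.* Fix a position $l$ and a power of two $s$ in this range. Let $\Omega_{l,s}$ be the set of keys in $\Omega$ with $l(k)=l$ and $s(k)=s$. There are at most $r(n+1)$ such sets, so it suffices to prove that

$$
\Pr\nolimits_k(\Omega_{l,s})\le\frac{Cn}\lambda. \tag{4.5}
$$

Use the parameters (4.1) with $a=|X|$ and $b=|Y|$. Since $a,b\le q\le\zeta N$ and $m+1\le r$,

$$
\frac\gamma s\ge\lambda^{-r}\min\left(\frac1s,\frac1a,\frac1b,\frac s{ab}\right)\ge\frac{\lambda^{-r}}{\zeta N}=\frac{\lambda^r}N. \tag{4.6}
$$

Choose a random sample $S$, with all choices independent, as follows. Each point of $X$ is put in $S_0$ with probability $\gamma_0$, and each point of $Y$ is put in $S_{m+1}$ with probability $\gamma_{m+1}$. For $1\le i\le m$, $i\ne l$, each $e\in R_i$ with $\mu_i(e)>1/(2s)$ is put in $S_i$ with probability $\gamma_i$. There are at most $2s$ such pairs for each $i$. Hence

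$$
\mathbb E_S|S|\le\frac{2rs}\lambda. \tag{4.7}
$$

Say that $k\in\Omega_{l,s}$ *survives* if all entries of $\beta(k)$ outside position $l$ are selected. By the choice of $l(k)$, all these entries are eligible for selection. So $k$ survives with probability exactly $\gamma$.

Say that $k$ is *successful* if it survives and is moderate for the sets $A_k(S)$, $B_k(S)$. I claim that every $k\in\Omega_{l,s}$ is successful with probability at least $\gamma/2$.

Put $\gamma'=\prod_{i<l}\gamma_i$ and $\gamma''=\prod_{i>l}\gamma_i$, and condition on the survival of $k$. The two sets $A_k(S)$ and $B_k(S)$ remain independent. One of the bridges defining $A^l_k$ is the initial part of $\beta(k)$. Every other one differs from it in all positions, so it is selected with probability at most $\gamma'$. The same holds on the other side with $\gamma''$. By (4.4), the conditional expectation of the first product in (3.2) is at most

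$$
(1+\gamma'|X|\theta^l)(1+\gamma''|Y|\theta^{m-l})\le3s+\gamma|X||Y|\theta^m\le\gamma N\left(\frac3{\lambda^r}+\frac4D\right)\le\frac V4.
$$

Here we used $\gamma'|X|\le s$, $\gamma''|Y|\le s$, formula (4.6) and $r\ge2$. The second product in (3.2) satisfies the same bound. The claim follows from Markov's inequality.

For $e\in R_l$ put

$$
\nu(e)=\Pr\nolimits_k\bigl(k\in\Omega_{l,s},\ e_l(k)=e\bigr),\qquad
\psi_S(e)=\Pr\nolimits_k\bigl(k\in\Omega_{l,s},\ e_l(k)=e,\ k\text{ is successful}\bigr).
$$

Then $\nu(e)\le1/s$, $\psi_S(e)\le\Phi_S(e)$ and $\mathbb E_S\psi_S(e)\ge\gamma\nu(e)/2$.

To bound the second moment of $\psi_S(e)$, take two keys $k,k'\in\Omega_{l,s}$ with $e_l(k)=e_l(k')=e$. If their bridges agree in no other position, both survive with probability $\gamma^2$. In any case both survive with probability at most $\gamma$.

Now fix $k$ and a position $i\ne l$. If $\beta(k')$ agrees with $\beta(k)$ in the positions $l$ and $i$, then its part between these positions is a bridge between two prescribed points. By (2.3) such keys $k'$ have probability at most $\Lambda/N$. There are $m+1\le r$ choices of $i$. Therefore, by (2.1) and (4.6),

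$$
\mathbb E_S\psi_S(e)^2\le\gamma^2\nu(e)^2+\gamma\nu(e)\frac{r\Lambda}N\le\frac{2\gamma^2\nu(e)}s=w\gamma\nu(e).
$$

Since $\min(z,w)\ge z-z^2/(4w)$ for $z\ge0$, it follows that

$$
\mathbb E_S\min(\Phi_S(e),w)\ge\frac{\gamma\nu(e)}4.
$$

Sum this over $e\in R_l$ and apply (4.2), which holds for every sample. Together with (4.7) this gives

$$
\frac\gamma4\Pr\nolimits_k(\Omega_{l,s})\le\frac{8\gamma}\lambda+10n\cdot\frac{2\gamma}s\cdot\frac{2rs}\lambda .
$$

This is (4.5). Proposition 3 is proved.

## 5. The completion of one cipher query

Fix a good pair $(\tau,k)$, and list the elements of $Q_E$ as $(x_1,y_1),\dots,(x_q,y_q)$. A *route* for a query $(x,y)$ is a sequence of pairs $(u_l,v_l)$, $1\le l\le r$, such that

$$
u_1=x+k_0,\qquad u_{l+1}=v_l+k_l\quad(1\le l<r),\qquad y=v_r+k_r.
$$

We have $E_k(x)=y$ if and only if $P$ contains a route for $(x,y)$, and $P$ contains at most one such route. Under the rule (2.2), a route is a directed walk from the head of the edge of $(x,y)$ to its tail.

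We shall add routes for the queries one after the other. The *state* at time $i$ consists of three things:

- a partial permutation $\mathcal P$, which is the union of $Q_P$ and of routes for the first $i$ queries;
- the graph formed by the edges of $\mathcal P$ and the edges of the remaining queries $(x_h,y_h)$, $h>i$;
- an integer $\rho(T)$, called the *rank*, for each component $T$ of this graph.

Thus the edge of a query is deleted when its route is added. The graph will always be a forest, and isolated vertices count as trees. At time $0$ the graph is $\Gamma(\tau,k)$, and $\rho(T)$ is the number of edges of a longest path in $T$.

Consider a state at time $i<q$. Let $(x,y)$ be the next query, $e$ its edge and $T$ the tree containing $e$. Put $M=N-|\mathcal P|$. By (2.1), $M\ge N/2$.

Call a pair $(u,v)$ *old* if it belongs to $\mathcal P$. Call it *new* if $u\notin\operatorname{dom}\mathcal P$ and $v\notin\operatorname{ran}\mathcal P$. A route is *possible* if each of its pairs is old or new. If $d$ of its positions hold new pairs, its *weight* is $M^{-d}$. Since the graph is a forest, $d\ge1$.

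**Definition of clean routes.** *Take a possible route for $(x,y)$ with $d$ new pairs. For $1\le h\le d-1$ let $T_h$ be the tree that contains the head of the $h$-th new pair. The route is clean if the trees $T,T_1,\dots,T_{d-1}$ are distinct.*

Deleting $e$ splits $T$ into two trees. Let $T_0$ be the one containing the head of $e$, and $T_d$ the one containing its tail. The $h$-th new pair of a clean route leads from $T_{h-1}$ to $T_h$, and the trees $T_0,\dots,T_d$ are distinct. So the new pairs have distinct inputs and distinct outputs, and adding them to $\mathcal P$ gives a partial permutation.

The new edges join $T_0,\dots,T_d$ into one tree $T'$, and the graph is again a forest. We put

$$
\rho(T')=\rho(T)+\rho(T_1)+\dots+\rho(T_{d-1}), \tag{5.1}
$$

and leave the other ranks unchanged. This defines the state at time $i+1$. Only states reached through clean routes will be considered.

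Adding a route may create long paths. We need to know that their length comes only from the routes themselves. Call two edges of $\mathcal P$ *tied* if they are consecutive on the route of a completed query. The *score* $\operatorname{sc}(\pi)$ of a path $\pi$ is its number of edges minus the number of its pairs of consecutive edges that are tied. A path without edges has score $0$. Extending a path does not decrease its score.

**Lemma 4.** *In every state, every path in a tree has score at most the rank of that tree.*

*Proof of Lemma 4.* This is clear at time $0$. Suppose it holds before a step, and let $\pi$ be a path in $T'$. Edges that were tied remain tied. So if $\pi$ contains no new edge, the statement follows from the induction hypothesis and (5.1).

Suppose that $\pi$ contains a new edge. The added route is a directed walk in a forest, hence a path. The edges it shares with $\pi$ therefore form a subpath $\pi_0$. Traverse $\pi$ in the direction of the route and write $\pi=\pi'\pi_0\pi''$.

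The paths $\pi'$ and $\pi''$ contain no edge of the route, and either may be a single vertex. They lie in trees $T_h$ and $T_{h'}$ with $0\le h<h'\le d$. All consecutive edges of $\pi_0$ are now tied. Hence the new score of $\pi$ is at most

$$
\operatorname{sc}(\pi')+1+\operatorname{sc}(\pi''), \tag{5.2}
$$

where from here on scores refer to the state before the step.

If $h>0$, then $\operatorname{sc}(\pi')\le\rho(T_h)$. If $h'<d$, then $\operatorname{sc}(\pi'')\le\rho(T_{h'})$. It remains to show that the terms of (5.2) not bounded in this way add up to at most $\rho(T)$.

If $h=0$, then $\pi'$ ends on the initial part of the route, which lies in $T_0$. Extend $\pi'$ backwards along this part to the head of $e$. If $h'=d$, extend $\pi''$ in the same way along the final part of the route to the tail of $e$. The edge $e$ together with these extended paths (none, one or two of them) is a path in $T$.

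The edge $e$ is tied to no other edge. So the score of this path is at least $1$ plus the scores of those among $\pi',\pi''$ that lie in $T$. By the induction hypothesis this score is at most $\rho(T)$. Lemma 4 is proved.

**Definition of good states.** *A state is good if, for each $1\le j\le r+1$, at most $2Kq\theta^{j-1}$ trees have rank at least $j$.*

By condition (iii), the state at time $0$ satisfies these inequalities even with $K$ in place of $2K$. In a good state all ranks are at most $r$, because $2Kq\theta^r<1$.

The trees of $\Gamma(\tau,k)$ have degrees at most $2^r$ and no path with $r+1$ edges, so they have at most $C$ edges. A tree of rank at most $r$ has been formed from at most $r$ non-trivial initial trees. We say that it *owns* their queries. Each completed query has added at most $r$ edges. Consequently,

$$
\text{in a good state each tree has at most } C \text{ vertices and owns at most } C \text{ queries.} \tag{5.3}
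$$

**Lemma 5.** *Let the state at time $i<q$ be good, and let the edge of the next query lie in a tree of rank $j$. Then the total weight of the clean routes for this query is at least*

$$
\frac{1-C\theta^{r+1-j}}{N-i}.
$$

*Proof of Lemma 5.* A possible route with $d$ new pairs is determined by the outputs $z_1,\dots,z_{d-1}$ of its first $d-1$ new pairs. Indeed, the output of the last new pair is then found by going back from $y$ through old pairs.

If the route is not clean, then some vertex $[z_h+k_1]$ lies in one of the trees $T,T_1,\dots,T_{h-1}$. By (5.3), at most $CN^{d-2}$ sequences $(z_1,\dots,z_{d-1})$ have this property. So the possible routes that are not clean have total weight at most $C/N^2$. As $1/N=\theta^{r+1}$, it is enough to estimate the total weight of all possible routes.

Put $N'=N-i$. Let $V_0$ be the set $G$ with the points $u_1$ of the $i$ completed routes removed. For $1\le l\le r$ let $V_l$ be $G$ with their points $v_l+k_l$ removed. Each of these sets has $N'$ elements. Define a matrix $W_l$, with rows indexed by $V_{l-1}$ and columns by $V_l$, by

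$$
W_l(z,z')=\begin{cases}1&\text{if }(z,z'+k_l)\text{ is old},\\ 1/M&\text{if }(z,z'+k_l)\text{ is new},\\0&\text{otherwise.}\end{cases}
$$

These matrices are doubly stochastic. The total weight of the possible routes is $(W_1\cdots W_r)(x+k_0,y)$.

Let $O_l$ be the $0$–$1$ matrix formed by the old entries of $W_l$, and let $\mathbf 1$ be the all-one column vector. Then

$$
W_l=O_l+\frac1M(\mathbf 1-O_l\mathbf 1)(\mathbf 1-O_l^{\mathsf T}\mathbf 1)^{\mathsf T}. \tag{5.4}
$$

The number $\mathbf 1^{\mathsf T}O_{s+1}\cdots O_{s+\ell}\mathbf 1$ counts certain directed walks with $\ell$ old edges. These walks are paths, and I claim that no two consecutive edges of them are tied.

Suppose that the pairs $(u,v)$ and $(u',v')$ stand in rounds $l$ and $l+1$ of such a walk and are tied. They occur in the same order on a completed route, since the graph has no cycle. Say they occur there in rounds $l'$ and $l'+1$. Then $k_l=v+u'=k_{l'}$, so $l=l'$ by condition (i). This contradicts $u\in V_{l-1}$.

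So these paths have score $\ell$. By Lemma 4 they lie in trees of rank at least $\ell$. Since the state is good, (5.3) gives

$$
\mathbf 1^{\mathsf T}O_{s+1}\cdots O_{s+\ell}\mathbf 1\le Cq\theta^{\ell-1}\le CN\theta^\ell. \tag{5.5}
$$

Follow old pairs forwards from $x+k_0$ as far as possible, reaching a point $\xi\in V_a$. Follow old pairs backwards from $y$ as far as possible, reaching a point $\eta\in V_b$. These two walks and the edge $e$ form a directed walk with $a+1+(r-b)$ edges, no two consecutive ones of which are tied. By Lemma 4, $a+1+r-b\le j$. Hence

$$
g:=b-a\ge r+1-j\ge1.
$$

The total weight we want to estimate is $(W_{a+1}\cdots W_b)(\xi,\eta)$.

Identify each $V_l$ with $\{1,\dots,N'\}$, and put

$$
J=\mathbf 1\mathbf 1^{\mathsf T},\qquad\Pi=\mathrm{Id}-\frac J{N'},\qquad F_l=O_l+\frac{O_lJO_l}M.
$$

As $W_l$ is doubly stochastic and $\Pi\mathbf 1=0$, formula (5.4) gives $W_l=J/N'+\Pi F_l\Pi$. Hence

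$$
W_{a+1}\cdots W_b=\frac J{N'}+\Pi F_{a+1}\Pi\cdots\Pi F_b\Pi .
$$

Row $\xi$ of $F_{a+1}$ and column $\eta$ of $F_b$ vanish, by the choice of $a$ and $b$. It follows that

$$
(W_{a+1}\cdots W_b)(\xi,\eta)=\frac1{N'}+\frac1{N'^2}\,\mathbf 1^{\mathsf T}F_{a+1}\Pi\cdots\Pi F_b\mathbf 1. \tag{5.6}
$$

Expand all the matrices $F_l$ and $\Pi$ in the last product. We get fewer than $4^r$ terms. Up to sign, each term is a product of some number $t\le2r$ of expressions of the form (5.5), divided by $t-1$ factors equal to $M$ or $N'$. The lengths $\ell$ of these expressions add up to at least $g$.

Since $M,N'\ge N/2$, each term is at most $CN\theta^g$ in absolute value. Thus (5.6) is at least $(1-C\theta^g)/N'$. Lemma 5 is proved.

## 6. The proof of Proposition 2

Define a random sequence of states, starting from the state at time $0$. If the state at time $i<q$ is good, choose a clean route for the next query with probability proportional to its weight, and add it. If the state is not good, stop.

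For a step made at time $i$, let $w_i$ be the total weight of the clean routes. Let $j_i$ be the rank of the tree containing the edge of the query. By Lemma 5 and (2.1), $w_i\ge1/(2N)$.

A uniformly distributed permutation extending $\mathcal P$ contains a given clean route with $d$ new pairs with probability $1/(M)_d\ge M^{-d}$. Different routes give disjoint events. Conditionally on containing the route, the permutation is uniformly distributed among the extensions of the enlarged partial permutation. Backward induction on $i$ therefore yields

$$
f(\tau,k)\ge\mathbb E\left(\mathbf 1_{\mathcal G}\prod_{i=0}^{q-1}w_i\right), \tag{6.1}
$$

where $\mathcal G$ is the event that all states of the process are good.

The rank of the tree owning a given query never decreases. So every query that was processed in a tree of rank at least $j$ is owned by a tree of rank at least $j$ in the last state from which a step is made. That state is good. By (5.3), we always have

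$$
\#\{i:\ \text{a step is made at time } i \text{ and } j_i\ge j\}\le Cq\theta^{j-1},\qquad1\le j\le r. \tag{6.2}
$$

In particular $\sum_i\theta^{r+1-j_i}\le Cq\theta^r=C/D$. Lemma 5 now shows that

$$
\prod_{i=0}^{q-1}w_i\ge\frac{1-C/D}{(N)_q}\qquad\text{on the event }\mathcal G. \tag{6.3}
$$

It remains to estimate the probability of $\mathcal G$. Call a step a *$j$-merger* if at least one of the trees $T_1,\dots,T_{d-1}$ has positive rank and the resulting tree has rank at least $j$. The number of trees of rank at least $j$ can increase only at a $j$-merger, and then by at most one. So if $\mathcal G$ fails, then for some $1\le j\le r+1$ there are more than $Kq\theta^{j-1}$ steps that are $j$-mergers.

At a given step, a given clean route with $d$ new pairs is chosen with probability $M^{-d}/w_i\le CN^{-(d-1)}$. The route is determined by $z_1,\dots,z_{d-1}$. For $\ell\ge1$, the number of values of $z_h$ for which $T_h$ has rank $\ell$ is at most

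$$
Cq\theta^{\ell-1}=\frac{CN\theta^\ell}D .
$$

Sum over $d$ and over the possible ranks of $T_1,\dots,T_{d-1}$. We find that the step at time $i$ is a $j$-merger with conditional probability at most

$$
\frac CD\,\theta^{\max(j-j_i,\,0)}.
$$

By (6.2), the expected number of $j$-mergers is at most

$$
\frac CD\sum_{\ell=1}^rq\theta^{\ell-1}\theta^{\max(j-\ell,\,0)}\le\frac CD\,q\theta^{j-1}.
$$

Markov's inequality gives $\mathbb P(\mathcal G)\ge1-C/D$. Together with (6.1) and (6.3) this proves Proposition 2, and with it the Theorem.

## Appendix. The upper bound in Corollary 2

The following form of the attack in [4] works for every key schedule. Choose $L=L(r)$ so large that, for all $N\ge L$, a binomial random variable with parameters $N$ and $L/N$ is at least $r+2$ with probability at least $0.9$. This is possible by Chebyshev's inequality.

Choose independent random sets $S_0,\dots,S_r\subset G$, each containing every point independently with probability $\sigma=(L/N)^{1/(r+1)}$. If their total size exceeds $20(r+1)\sigma N$, reject. This happens with probability at most $0.05$. Otherwise query the cipher oracle on $S_0$, and query $P$ on $S_1\cup\dots\cup S_r$. This takes at most $CN^{r/(r+1)}$ queries.

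For $k'\in G^{r+1}$ call a plaintext $x$ *covered* if $x\in S_0$ and, for every $1\le l\le r$, the input of $P$ in round $l$ of the computation of $E_{k'}(x)$ belongs to $S_l$. The distinguisher can find the covered plaintexts and compute $E_{k'}$ on them. It accepts if, for some $k'$, the oracle agrees with $E_{k'}$ on at least $r+2$ covered plaintexts.

Fix $P$ and $k'$. In each round, different plaintexts give different inputs. Hence the number of covered plaintexts is binomial with parameters $N$ and $L/N$. Taking $k'=k$, we see that in the real world the distinguisher accepts with probability at least $0.85$.

In the ideal world the cipher oracle is independent of $P$ and of the sets $S_l$. So the distinguisher accepts with probability at most

$$
N^{r+1}\binom N{r+2}\left(\frac LN\right)^{r+2}\frac1{(N)_{r+2}}\le\frac CN .
$$

For large $N$ its advantage exceeds $\frac12$.
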